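\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\cInd}{\mathrm{c\text{-}Ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}

\title[Finiteness for Derived Hecke Algebras and $\Bun_G$]{Finiteness of Derived Hecke Algebras and Finitely Generated Sheaves on $\Bun_G$}
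\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth representations of a $p$-adic reductive group $G$ at a prime $\ell\neq p$ for which they may have infinite projective dimension. Dat, Helm, Kurinczuk and Moss proved that the Hecke algebras of $G$ are finite over finitely generated centers. We prove the same for derived Hecke algebras, at every level and every $\ell\ne p$, as part of an Evens--Venkov theorem for $G$. We then show that the Hecke operators of Fargues and Scholze preserve finitely generated sheaves on $\Bun_G$, which answers a question of Gleason, Hamann, Ivanov, Louren\c{c}o and Zou. A finitely generated mod $\ell$ sheaf is compact exactly when the Chern classes of the universal bundle act nilpotently on it. As an application, if $\ell$ exceeds a bound independent of the residue field, then a representation with generic $L$-parameter is projective over every compact open subgroup.
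\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to control the higher $\Ext$ groups between modular representations of a $p$-adic reductive group, and between sheaves on the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. In characteristic zero these groups vanish in large degrees. In characteristic $\ell$ this fails as soon as the group contains an element of order $\ell$.

The categorical local Langlands conjecture suggests what should replace the vanishing. Fargues and Scholze \cite{FS} expect compact sheaves on $\Bun_G$ to correspond to coherent sheaves on the stack $\Par_G$ of $L$-parameters whose singular support is nilpotent in the sense of \cite{AG}. In Zhu's form of the conjecture \cite{Zhu}, the singular support condition is dropped and compact sheaves are replaced by the larger class of finitely generated sheaves. Now $\Par_G$ is a local complete intersection. Hence $\Ext$ groups between coherent sheaves are locally finitely generated over a polynomial ring of cohomology operators. Moreover, coherent sheaves are stable under tensoring with vector bundles, and they are perfect on the smooth locus. We prove counterparts of these statements on $\Bun_G$ without assuming any case of the conjecture.

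To state the results, fix a nonarchimedean local field $F$ with residue field of order $q$ and characteristic $p$, a connected reductive group $G$ over $F$, and a prime $\ell\neq p$. Let $\Lambda$ be a noetherian $\Z_\ell$-algebra and put $k=\overline{\F}_\ell$. All representations of $G(F)$ are smooth, and $\Ext$ groups and cohomology are computed among smooth representations. We rely on the following result \cite[Thm 1.2]{DHKM}.

\begin{mainthm}[Dat--Helm--Kurinczuk--Moss]\label{DHKM}
Let $N$ be a finitely generated representation of $G(F)$ over $\Lambda$. There is a finitely generated $\Lambda$-subalgebra $Z$ of the Bernstein center over which $N$ is admissible. That is, $N^K$ is a finite $Z$-module for every compact open subgroup $K$.
\end{mainthm}

This gives the finiteness of the degree zero part of the derived Hecke algebra
\[
\mathbf{H}_K=\Ext^*_{G(F)}(\Lambda[G(F)/K],\Lambda[G(F)/K]).
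\]
Venkatesh \cite{Ven} computed $\mathbf{H}_K$ when $G$ is split, $K$ is hyperspecial, $q=1$ in $\Lambda=\Z/\ell^m$, and $\ell$ is prime to the order of the Weyl group. We know of no earlier finiteness theorem for general $G$, $K$ and $\ell$. Our first result is an analogue of the theorem of Evens \cite{Eve} and Venkov \cite{Vk} for finite groups.

\begin{mainthm}[Finite Generation]\label{A}
There are classes $c_1,\dots,c_n$ of positive even degree in $H^*(G(F),\Z_\ell)$ with the following property. Let $N$ and $Z$ be as in Theorem \ref{DHKM}, and let $M$ be a finitely generated representation. Assume that $\Lambda$ is regular or that $M=\Lambda[G(F)/K]$. Then $\Ext^*_{G(F)}(M,N)$ is a finite module over $Z[c_1,\dots,c_n]$.

In particular, for every $\Lambda$ and $K$, the algebra $\mathbf{H}_K$ is noetherian and is finite over its graded center, which is a finitely generated $\Lambda$-algebra.
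\end{mainthm}

We turn to the category $D(\Bun_G,\Lambda)=D_{\mathrm{lis}}(\Bun_G,\Lambda)$ of \cite{FS}. An object has a stalk at each $b$ in the Kottwitz set $B(G)$, and this stalk is a complex of representations of a reductive group $G_b(F)$. We call the object \emph{finitely generated} if only finitely many stalks are nonzero and each is bounded with finitely generated cohomology. One could instead follow \cite{Zhu} and ask that the stalks be built from compact inductions of $\Lambda$-finite representations of compact open subgroups. Proposition \ref{gen} shows that the two conditions agree.

Fargues and Scholze proved that their Hecke operators $T_V$ preserve compact objects. Gleason, Hamann, Ivanov, Louren\c{c}o and Zou \cite[\S 12]{GHILZ} ask whether they also preserve finitely generated objects. They do.

\begin{mainthm}[Hecke Stability]\label{B}
Let $\Lambda$ be a noetherian $\Z_\ell[\sqrt q]$-algebra, and let $V$ be a representation of $\widehat G$ on a finite projective $\Lambda$-module. Then $T_V$ preserves the finitely generated objects of $D(\Bun_G,\Lambda)$.
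\end{mainthm}

Next fix a faithful $F$-representation $r:G\to \mathrm{GL}_n$. The fiber of the universal bundle at a point of the curve has Chern classes $c_i(r)\in H^{2i}(\Bun_G,k)$, which act on every sheaf. Their nilpotence plays the role of the nilpotent singular support condition.

\begin{mainthm}[Compactness Criterion]\label{C}
Let $A,B\in D(\Bun_G,k)$ be finitely generated.
\begin{enumerate}
\item $A$ is compact if and only if each $c_i(r)$ has nilpotent image in $\Ext^*(A,A)$.
\item $\Ext^*(A,B)$ is finite over $Z[c_1(r),\dots,c_n(r)]$ for some finitely generated algebra $Z$ of excursion operators.
\end{enumerate}
\end{mainthm}

In \S\ref{generic} we relate this criterion to $L$-parameters. Call a semisimple parameter $\varphi$ over $k$ \emph{generic} if the cyclotomic character is not a subquotient of the representation $\mathrm{Ad}\circ\varphi$ of $W_F$ on $\gh=\mathrm{Lie}\,\widehat G$. For this application we need $\ell$ to be \emph{large for $G$} (Definition \ref{large}). This holds above a bound that does not depend on $q$, and for $\mathrm{GL}_n$ it holds when $\ell>n$.

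\begin{mainthm}[Generic Parameters]\label{D}
Suppose that $\ell$ is large for $G$ and that $\varphi$ is generic. There is a function $z$ on $\Par_{G,k}$ with $z(\varphi)=1$ such that:
\begin{enumerate}
\item every finitely generated object of $D(\Bun_G,k)$ on which $z$ acts invertibly is compact;
\item every representation of $G(F)$ over $k$ on which $z$ acts invertibly is projective over each compact open subgroup, and has projective dimension at most the $F$-rank of $G$.
\end{enumerate}
In particular, (2) applies to every irreducible representation with Fargues--Scholze parameter $\varphi$.
\end{mainthm}

Such representations thus behave as they would in banal characteristic. For inner forms of $\mathrm{GL}_n$, M\'inguez and S\'echerre \cite{MS} studied a related class of banal representations. Feng \cite{Fen} connected the Tate cohomology of an automorphism of order $\ell$ with Fargues--Scholze parameters. Our argument is different, and it must treat elementary abelian subgroups of all ranks, since cyclic subgroups do not detect projectivity.

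Appendix \ref{examples} contains some examples concerning the hypotheses.

\section{Representations of $G(F)$}

In this section we prove Theorem \ref{A}. The first subsection reduces questions about finitely generated representations to questions about compact open subgroups. The second constructs the classes $c_i$.

\subsection{Compact Inductions Generate}

Write $D(G,\Lambda)$ for the derived category of representations of $G(F)$. If $U$ is an open pro-$p$ subgroup, then $\cInd_U^{G(F)}\Lambda$ is projective. The compact objects of $D(G,\Lambda)$ are the bounded complexes of finitely generated projectives, which we also call \emph{perfect}.

We use the depth decomposition \cite[Appendix A]{Dat1}. For each $e$, the representations of depth at most $e$ form a direct factor of the category, and there is an open pro-$p$ subgroup $U$ such that all of them are generated by their $U$-invariants. A finitely generated representation has bounded depth. The Bernstein center preserves all subrepresentations, so Theorem \ref{DHKM} implies that a subrepresentation of a finitely generated representation is finitely generated. Hence every finitely generated representation has a resolution, possibly infinite, by finitely generated projectives.

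Let $\cB$ be the extended Bruhat--Tits building. It is contractible, its dimension $d$ is the $F$-rank of $G$, and $G(F)$ acts on it properly and cocompactly by isometries. After subdividing, we may regard $\cB$ as a locally finite simplicial complex in which the stabilizer $G_\sigma$ of each simplex $\sigma$ is compact open and fixes $\sigma$ pointwise.

The next proof uses coefficient systems as in \cite{SS}, together with a limit argument in the spirit of \cite{Bro}.

\begin{proposition}\label{gen}
An object of $D(G,\Lambda)$ is bounded with finitely generated cohomology if and only if it lies in the thick subcategory generated by the representations $\cInd_K^{G(F)}\tau$, where $K$ is compact open and $\tau$ is finite over $\Lambda$.
\end{proposition}

\begin{proof}
The first condition defines a thick subcategory, and it contains the compact inductions. For the converse it suffices to treat a finitely generated representation $M$. The complex $X=C_\bullet(\cB)\otimes M$, with the diagonal action, is quasi-isomorphic to $M$.

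Fix $o\in\cB$. Given a finite subset $S\subset M$ and $R>0$, let $M_\sigma$ be the $\Lambda$-span of
\[
\{gs: s\in S,\ g\in G(F),\ \mathrm{dist}(go,v)\le R \text{ for all vertices } v \text{ of }\sigma\}.
\]
The elements $g$ that occur form a compact set, so $M_\sigma$ is finite over $\Lambda$. We have $gM_\sigma=M_{g\sigma}$, and $M_\sigma\subset M_{\sigma'}$ when $\sigma'$ is a face of $\sigma$. The $M_\sigma$ therefore define a subcomplex $X_{S,R}\subset X$. Each of its terms is a finite sum of representations $\cInd_{G_\sigma}^{G(F)}M_\sigma$, and $X$ is the filtered union of the $X_{S,R}$.

Since $M$ has a resolution by finitely generated projectives, $\Hom_{D(G,\Lambda)}(M,-)$ commutes with filtered colimits of complexes concentrated in degrees $[-d,0]$. So the isomorphism $M\cong X$ factors through some $X_{S,R}$. Thus $M$ is a direct summand of $X_{S,R}$ in $D(G,\Lambda)$.
\end{proof}

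\subsection{Systems of Parameters}

\begin{definition}
A finite family $c=(c_1,\dots,c_n)$ of classes of positive even degree in $H^*(G(F),k)$ is a \emph{system of parameters} if $H^*(E,k)$ is finite over $k[c]$ for every elementary abelian $\ell$-subgroup $E\subset G(F)$. No minimality is required. We use the same term for classes with coefficients in $\F_\ell$ or $\Z_\ell$ whose images over $k$ have this property.
\end{definition}

Replacing each $c_i$ by a positive power preserves this property.

Let $C$ be the completion of an algebraic closure of $F$, and fix an isomorphism $\mu_\ell(C)\cong\F_\ell$. A vector bundle on a small v-stack $Y$ over $\Spd C$ has Chern classes in $H^{2i}(Y,\F_\ell)$. As usual, they are defined by the Kummer sequence and the projective bundle formula. They are functorial and satisfy the Whitney formula. Following Grothendieck \cite{Gro}, we apply this to the bundle defined by $r$ on $Y=[\Spd C/\underline{G(F)}]$. By \cite[Thm V.1.1]{FS} we have $D_{\text{\'et}}(Y,\F_\ell)=D(G,\F_\ell)$, so we obtain classes $c_i(r)\in H^{2i}(G(F),\F_\ell)$.

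\begin{lemma}\label{chern}
The classes $c_i(r)$ form a system of parameters. Suitable powers of them lift to $H^*(G(F),\Z_\ell)$.
\end{lemma}

\begin{proof}
On an elementary abelian $\ell$-subgroup $E$, the representation $r\otimes C$ is a sum of characters $\chi_1,\dots,\chi_n$. They generate the character group because $r$ is faithful. Hence $H^*(E,k)$ is finite over the subring generated by the first Chern classes of the $\chi_j$. These are integral over their elementary symmetric functions, which are the restrictions of the $c_i(r)$.

For $j>0$, the group $H^j(G_\sigma,\Z_\ell)$ is killed by the order of a Sylow pro-$\ell$ subgroup of $G_\sigma$, and this subgroup is finite. By the spectral sequence for the action on $\cB$, some power $\ell^a$ kills $H^j(G(F),\Z_\ell)$ for all $j>d$.

The connecting map for $0\to\Z/\ell\to\Z/\ell^{m+1}\to\Z/\ell^m\to0$ is a derivation. So the $\ell$-th power of an even class modulo $\ell^m$ lifts modulo $\ell^{m+1}$. Therefore some power $x$ of $c_i(r)$, of degree greater than $d$, lifts to a class $\tilde x$ modulo $\ell^{a+1}$. The obstruction to lifting $x$ to $\Z_\ell$ is $\ell^a$ times the obstruction to lifting $\tilde x$, and so it vanishes.
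\end{proof}

If $K$ is compact open and $U\subset K$ is an open normal pro-$p$ subgroup, then representations of $K/U$ form a direct factor of the representations of $K$. In particular, cohomology classes on $G(F)$ restrict to classes on $K/U$.

\begin{lemma}\label{evens}
Let $\Lambda_0$ be $\Z_\ell$ or $k$, and let $c$ be a system of parameters with coefficients in $\Lambda_0$. Let $R$ be a noetherian $\Lambda_0$-algebra and $L$ a finite $R[K/U]$-module. Then $H^*(K/U,L)$ is finite over $R[c]$.
\end{lemma}

\begin{proof}
A Sylow pro-$\ell$ subgroup $P\subset K$ maps isomorphically onto a Sylow $\ell$-subgroup of $K/U$. Restriction to $P$ is injective, so it suffices to treat $H^*(P,L)$. Evens \cite{Eve} proved that this is finite over $H^*(P,R)$. We may thus assume $L=R$.

The algebra $H=H^*(P,k)$ is noetherian \cite{Eve,Vk}. By Quillen's theorem \cite{Qui}, the kernel $I$ of its restriction to the elementary abelian subgroups of $P$ is nilpotent. By hypothesis $H/I$ is finite over $k[c]$. Each $I^j/I^{j+1}$ is finite over $H/I$, so $H$ is finite over $k[c]$. This settles the case $\Lambda_0=k$.

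Now let $\Lambda_0=\Z_\ell$. The module $H^*(P,\Z_\ell)/\ell$ embeds in $H^*(P,\F_\ell)$. By Nakayama's lemma in each degree, $H^*(P,\Z_\ell)$ is finite over $\Z_\ell[c]$. The universal coefficient sequence
\[
0\to H^*(P,\Z_\ell)\otimes R\to H^*(P,R)\to \mathrm{Tor}_1^{\Z_\ell}(H^{*+1}(P,\Z_\ell),R)\to0
\]
is $R[c]$-linear. Its outer terms are finite over $R[c]$, since they can be computed from a resolution of $H^*(P,\Z_\ell)$ by finite free $\Z_\ell[c]$-modules.
\end{proof}

For a system of parameters over $k$, define the Koszul object (compare \cite{BIK})
\[
\cK(c)=\bigotimes_{i}\mathrm{Cone}\big(c_i:k\to k[\deg c_i]\big).
\]

\begin{lemma}\label{koszul}
The restriction of $\cK(c)$ to any compact open subgroup $K$ is perfect. If $M\in D(G,k)$ is bounded with finitely generated cohomology, then $M\otimes\cK(c)$ is perfect.
\end{lemma}

\begin{proof}
The cohomology of $\cK(c)$ is finite dimensional with trivial action. So $\cK(c)|_K$ comes from a bounded complex of finite $k[K/U]$-modules. Let $\tau$ be a simple $k[K/U]$-module. By Lemma \ref{evens}, $\Ext^*_{K/U}(\tau,\cK(c))$ is finite over $k[c]$. The long exact sequence for the $i$-th cone shows that it is killed by $c_i^2$. It is therefore finite dimensional. Hence $\cK(c)|_K$ has finite injective dimension, and it is perfect because $k[K/U]$ is self-injective.

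For the second claim, Proposition \ref{gen} allows us to take $M=\cInd_K^{G(F)}\tau$ with $\tau$ finite dimensional. Then $M\otimes\cK(c)=\cInd_K^{G(F)}(\tau\otimes\cK(c)|_K)$, which is perfect by the first claim.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Let $c$ be the system of parameters over $\Z_\ell$ given by Lemma \ref{chern}. Suppose first that $M=\cInd_K^{G(F)}\tau$ with $\tau$ finite projective over $\Lambda$. This includes $M=\Lambda[G(F)/K]$. Choose an open normal pro-$p$ subgroup $U\subset K$ acting trivially on $\tau$. Frobenius reciprocity gives a $Z[c]$-linear isomorphism
\[
\Ext^*_{G(F)}(M,N)\cong H^*(K/U,\Hom_\Lambda(\tau,N^U)).
\]
The coefficient module is finite over $Z$, so Lemma \ref{evens} applies with $R=Z$.

The ring $Z[c]$ is noetherian. Hence the objects $M$ for which $\Ext^*(M,N)$ is finite over $Z[c]$ form a thick subcategory. If $\Lambda$ is regular, every finite $\Lambda[K/U]$-module has a finite resolution by $\Lambda[K/U]$-modules that are finite projective over $\Lambda$. By Proposition \ref{gen}, the subcategory then contains every finitely generated representation.

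Finally, take $M=N=\Lambda[G(F)/K]$. The image of $Z[c]$ in $\mathbf{H}_K$ is central, and $\mathbf{H}_K$ is finite over it. So is the graded center, being a submodule. This proves the last assertion. \qed

\begin{corollary}
If $\pi$ and $\pi'$ have finite length over $k$, then
\[
\prod_{i=1}^n(1-t^{2i})\cdot\sum_{j\ge0}\dim\Ext^j_{G(F)}(\pi,\pi')\,t^j
\]
is a polynomial.
\end{corollary}

\begin{proof}
The representation $\pi'$ is admissible. Run the same argument with $Z=k$ and with the classes $c_i(r)$ themselves.
\end{proof}

\section{Finitely Generated Sheaves on $\Bun_G$}

In this section we prove Theorems \ref{B} and \ref{C}. Throughout, $\Lambda$ is a noetherian $\Z_\ell[\sqrt q]$-algebra.

\subsection{Recollections}

We use the following facts from \cite[\S V.4, \S VII.7, Thm IX.2.2]{FS}.

\begin{enumerate}
\item[(B1)] There are stalk functors $i_b^*:D(\Bun_G,\Lambda)\to D(G_b,\Lambda)$ and extensions by zero $i_{b!}$. They commute with direct sums. An object $A$ with finitely many nonzero stalks is a finite iterated extension of the $i_{b!}i_b^*A$.
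\item[(B2)] An object is compact if and only if its stalks are perfect and only finitely many are nonzero.
\item[(B3)] For $U\subset G_b(F)$ open and pro-$p$, there is an object $A_{b,U}$ with
\[
R\Hom(A_{b,U},A)=(i_b^*A)^U.
\]
The compact objects form the thick subcategory generated by the $A_{b,U}$.
\item[(B4)] Each $T_V$ commutes with direct sums and preserves compact objects. It has a left adjoint, which is again a Hecke operator.
\end{enumerate}

By Proposition \ref{gen} and (B1), the finitely generated objects form the thick subcategory generated by the $i_{b!}\cInd_K^{G_b(F)}\tau$ with $\tau$ finite over $\Lambda$. By (B2), it contains the compact objects.

\begin{lemma}\label{amp}
For each compact object $Q$ there is an integer $a\ge0$ with the following property. If all stalks of $A$ are concentrated in degree $m$, then $\Hom(Q,A[j])=0$ for $|j-m|>a$.
\end{lemma}

\begin{proof}
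For $Q=A_{b,U}$ we can take $a=0$. The existence of $a$ is preserved by shifts, cones and direct summands.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

By (B1) we may assume that $A=i_{b!}M$, where $M$ is a finitely generated representation of $G_b(F)$. Let $P$ be a finitely generated projective generator of a bounded depth factor containing $M$. Choose a resolution $P_\bullet\to M$ by finite sums of copies of $P$. Put
\[
A_m=i_{b!}[P_m\to\dots\to P_0].
\]
This object is compact, and the cone of $A_m\to A$ has its stalks in degree $-m-1$.

We first bound the support and depth of $T_VA$. The object $T_Vi_{b!}P$ is compact. So its stalks vanish outside a finite set $\Sigma\subset B(G)$, and their cohomology has depth at most some $e$. These two conditions are preserved by shifts, cones and arbitrary direct sums. Since $T_V$ commutes with direct sums, they hold for $T_VA$ and for every $T_VA_m$.

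Fix $b'\in\Sigma$. Choose an open pro-$p$ subgroup $U\subset G_{b'}(F)$ such that representations of depth at most $e$ are generated by their $U$-invariants. On these representations, taking $U$-invariants is exact and kills no nonzero object. Let $Q$ be the image of $A_{b',U}$ under the left adjoint of $T_V$. Then $Q$ is compact, and for every object $A'$ we have
\[
H^j(i_{b'}^*T_VA')^U=\Hom(Q,A'[j]).
\]

Take $a$ as in Lemma \ref{amp}. With $A'=A$, we find that $H^j(i_{b'}^*T_VA)=0$ for $|j|>a$. With $A'$ the cone of $A_m\to A$, we find that
\[
H^j(i_{b'}^*T_VA_m)\to H^j(i_{b'}^*T_VA)
\]
is an isomorphism for $j>a-m$. The source is finitely generated because $T_VA_m$ is compact. Taking $m>2a$ shows that $i_{b'}^*T_VA$ is bounded with finitely generated cohomology. \qed

\subsection{Proof of Theorem \ref{C}}

From now on $\Lambda=k$. Then $D(\Bun_G,k)=D_{\text{\'et}}(\Bun_G,k)$, and pullback identifies this category with $D_{\text{\'et}}(\Bun_G\times\Spd C,k)$ \cite[Prop VII.6.6, Cor V.2.3]{FS}. The ring $H^*(\Bun_G,k)$ acts on all objects through the tensor product.

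We call a family $c$ in $H^*(\Bun_G,k)$ a \emph{system of parameters} if its restriction to $H^*(G_b(F),k)$ is one for every $b$. We define $\cK(c)\in D(\Bun_G,k)$ by the same formula as before.

Over $\Spd C$ the curve has a distinguished divisor, given by the untilt. Restrict the universal $G$-bundle to this divisor and apply $r$. This gives a vector bundle on $\Bun_G\times\Spd C$, and the $c_i(r)$ of the introduction are its Chern classes. At $b$ it is given by the faithful representation $G_b(F)\subset G(C)\to\mathrm{GL}_n(C)$. The first paragraph of the proof of Lemma \ref{chern} shows that the $c_i(r)$ form a system of parameters. So Theorem \ref{C} is a case of the next result.

\begin{theorem}\label{crit}
Let $c=(c_1,\dots,c_n)$ be any system of parameters on $\Bun_G$, and let $A$ and $B$ be finitely generated. Then $A$ is compact if and only if each $c_i$ is nilpotent in $\Ext^*(A,A)$. Moreover, $\Ext^*(A,B)$ is finite over $Z[c]$ for a finitely generated algebra $Z$ of excursion operators.
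\end{theorem}

\begin{proof}
By Lemma \ref{koszul} and (B2), the object $A\otimes\cK(c)$ is compact for every system of parameters $c$.

Suppose that the $c_i$ are nilpotent on $A$. After replacing them by powers, we may assume that they act by zero. Then $A\otimes\cK(c)$ is a direct sum of shifts of $A$, so $A$ is compact. Conversely, if $A$ is compact, then (B3) shows that $\Ext^j(A,A)=0$ for large $j$.

For the second assertion, we recall that \cite[\S\S2--3]{DHKM} proves Theorem \ref{DHKM} in a stronger form. The algebra $Z$ may be taken to consist of excursion operators, and the excursion operators of a Levi subgroup are integral over those of $G$. By \cite[Thm IX.7.2]{FS}, the excursion operators of $G$ act on the stalk at $b$ through this restriction map, up to an unramified twist. We can therefore choose a finitely generated algebra $Z$ of excursion operators over which the cohomology of every stalk of $B$ is admissible. By (B3), $\Ext^*(Q,B)$ is then a finite $Z$-module for each compact $Q$.

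Put $H_j=\Ext^*(A\otimes\cK(c_1,\dots,c_j),B)$ for $0\le j\le n$. We show by descending induction that $H_j$ is finite over $Z[c]$. For $j=n$ this follows from the compactness of $A\otimes\cK(c)$. The long exact sequence for the $j$-th cone embeds $H_{j-1}/c_jH_{j-1}$ in a shift of $H_j$, so this quotient is finite over $Z[c]$. Also $H_{j-1}$ vanishes in sufficiently negative degrees, because both of its arguments are bounded complexes of sheaves. Since $c_j$ has positive degree, the graded Nakayama lemma shows that $H_{j-1}$ is finite over $Z[c]$.
\end{proof}

\section{Generic Parameters (Proof of Theorem \ref{D})}\label{generic}

In this section we construct a second system of parameters on $\Bun_G$. Each of its members factors through a single $W_F$-invariant map $A\to T_{\gh}A[2](1)$, and this map must vanish at a generic parameter.

The construction uses the Chern class of the determinant line bundle. That this class acts on the Satake fiber functor through $\gh$ is an idea of Ginzburg \cite{Gin}, developed equivariantly in \cite{BF,YZ}. Dat \cite{Dat2} studied the corresponding Lefschetz operator on the Lubin--Tate and Drinfeld towers.

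\subsection{The Lefschetz Class}

Choose a maximal torus $T$ and a Borel subgroup containing it, over a splitting field of $G$. Let $\chi_1,\dots,\chi_n$ be the weights of $r$, and define
\[
\iota:X_*(T)\to X^*(T),\qquad \iota(\lambda)=\sum_i\langle\chi_i,\lambda\rangle\chi_i .
\]
We use a finite form of the $L$-group ${}^LG$.

\begin{definition}\label{large}
The prime $\ell$ is \emph{large for $G$} if:
\begin{enumerate}
\item $\ell$ does not divide the order of the absolute Weyl group;
\item $r$ can be chosen so that $\iota\otimes k$ is an isomorphism;
\item ${}^LG$ has a representation $V$ over $k$ with $\dim V<\ell$ whose trace form on $\gh$ is nondegenerate.
\end{enumerate}
\end{definition}

\begin{remark}
These conditions hold above a bound depending only on the based root datum with its Galois action. Indeed, $G$ splits over an extension of bounded degree, and we may obtain $r$ by restriction of scalars from a fixed faithful representation of the split form. We may induce $V$ from a fixed faithful representation of $\widehat G$ over $\Z$. This leaves finitely many possibilities for the two forms, all of them integral and nondegenerate over $\mathbb{Q}$. For $\mathrm{GL}_n$ and $\ell>n$ we can use the standard representations.
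\end{remark}

We assume that $\ell$ is large for $G$ and fix such $r$ and $V$. Put $E=T[\ell]$. First Chern classes embed $\mathrm{Sym}(X^*(T)\otimes k)$ in $H^*(E,k)$, and $H^*(E,k)$ is finite over this subring. We write $[\chi]\in H^2(E,k)$ for the class of a character $\chi$.

Let $\cH=[L^+G\backslash\mathrm{Gr}_G]$ be the local Hecke stack over $\Spd C$. It is pulled back from $\mathrm{Div}^1$, so $W_F$ acts on it. Each $\lambda\in X_*(T)$ is an $E$-fixed point of $\mathrm{Gr}_G$, and hence defines a map $j_\lambda:BE\to\cH$.

\begin{lemma}\label{xi}
On any closed finite union $\cH'\subset\cH$ of Schubert cells that is stable under $W_F$, there is a $W_F$-invariant class $\xi\in H^2(\cH',k(1))$ such that $j_\lambda^*\xi=[\iota(\lambda)]$ for all $\lambda$ in $\cH'$.
\end{lemma}

\begin{proof}
By pulling back along $r$, we may assume that $G=\mathrm{GL}_n$ and that $T$ is the diagonal torus. The Hecke stack then extends over $\Spd\mathcal{O}_F$. Its special fiber is the Witt vector Hecke stack, or the classical one if $F$ has characteristic $p$.

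The constant sheaf on a closed finite union of Schubert cells is universally locally acyclic. On such sheaves, restriction from $\Spd\mathcal{O}_C$ to either geometric fiber is an equivalence \cite[Prop VI.6.5, Cor VI.6.7]{FS}. This identifies the cohomology of the two fibers. The identification respects the Galois action. It also respects the maps $j_\lambda$, since these extend over $\Spd\mathcal{O}_C$.

On the special fiber, a pair of lattices has a relative determinant line bundle. In mixed characteristic this is provided by the functorial determinant of Bhatt and Scholze \cite[Thm 5.7]{BS}. The line bundle is defined over $\F_q$, so its first Chern class is Galois invariant. The determinant is multiplicative in short exact sequences. Hence, after replacing the bundle by its dual if necessary, $E$ acts on its fiber at $\lambda$ by $\prod_i\chi_i^{\langle\chi_i,\lambda\rangle}$. We take $\xi$ to be its first Chern class.
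\end{proof}

\subsection{Equivariant Constant Terms}

Geometric Satake \cite[Ch VI]{FS} attaches to a representation $V_1$ of ${}^LG$ a $W_F$-equivariant sheaf $\cS_{V_1}$ on $\cH$. It takes tensor products to convolution, which we write as $\star$. The unit is the sheaf $\delta$ supported on the base point $BL^+G$.

For $\lambda\in X_*(T)$, let $S_\lambda\subset\mathrm{Gr}_G$ be the semi-infinite orbit. It is stable under $E$. Consider the functor
\[
\Psi(\mathcal{F})=\bigoplus_\lambda R\Gamma_c(S_\lambda,\mathcal{F})[\langle2\rho,\lambda\rangle],
\]
with values in the derived category of $k[E]$-modules. By \cite[\S VI.9, \S VI.11]{FS}, we have $\Psi(\cS_{V_1})=V_1$ compatibly with tensor products, and the summands are the weight spaces of $\widehat T$. The group $E$ acts trivially on $\Psi(\cS_{V_1})$, because its action extends to the connected group $L^+T$. A morphism $f:\cS_{V_1}\to\cS_{V_2}[j]$ therefore has an image
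\[
\Psi(f)\in\Hom_k(V_1,V_2)\otimes H^j(E,k).
\]
On $\Ext^*(\delta,\delta)=H^*(BL^+G,k)$, the map $\Psi$ is restriction to $E$.

We need compatibility with tensor products for morphisms of all degrees.

\begin{lemma}\label{fusion}
For $f$ as above and any $V_3$, we have $\Psi(f\star\id_{\cS_{V_3}})=\Psi(f)\otimes\id_{V_3}$.
\end{lemma}

\begin{proof}
The assertion is over $C$, so we may enlarge $F$ and assume that $G$ and $T$ are split and $E\subset T(F)$. Let $Y=\Spd C\times\Spd C$. The group $E$ acts on the Beilinson--Drinfeld Grassmannian with two legs over $Y$. The shifted constant term, followed by pushforward to the base, gives a functor $\Psi_Y$ with values in sheaves on $Y\times BE$. It commutes with base change in $Y$.

Place $f$ on the first leg and $\cS_{V_3}$ on the second, and convolve. This gives a morphism $\tilde f$ between the fusion products. Its restriction to the diagonal is $f\star\id$. Where the legs have distinct images in $\mathrm{Div}^1$, it is $f\boxtimes\id$.

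By \cite[\S VI.9]{FS}, the functor $\Psi_Y$ sends these fusion products to local systems. The K\"unneth isomorphisms on the locus of distinct legs extend to identify them with the constant sheaves $V_1\otimes V_3$ and $V_2\otimes V_3$. On the diagonal, these identifications give the tensor structure of $\Psi$. Restricting $\Psi_Y(\tilde f)$ to geometric points thus defines a locally constant function
\[
Y\to\Hom_k(V_1\otimes V_3,V_2\otimes V_3)\otimes H^j(E,k).
\]
It equals $\Psi(f\star\id)$ on the diagonal and $\Psi(f)\otimes\id$ where the legs are distinct. Finally, $Y$ is connected by invariance of \'etale cohomology under change of algebraically closed base field \cite[Thm 19.5]{Sch}.
\end{proof}

Apply Lemma \ref{xi} to the support of $\cS_V$. Cup product gives a $W_F$-invariant morphism $\xi_V:\cS_V\to\cS_V[2](1)$. Recall that $\mathrm{Lie}\,\widehat T=X^*(T)\otimes k$, and put
\[
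\mathbf{h}=\sum_i\chi_i\otimes[\chi_i]\in\mathrm{Lie}\,\widehat T\otimes H^2(E,k).
\]

\begin{lemma}\label{weights}
The element $\Psi(\xi_V)$ is the image of $\mathbf{h}$ in $\End(V)\otimes H^2(E,k)$.
\end{lemma}

\begin{proof}
By hyperbolic localization \cite[\S IV.6]{FS}, the natural map from the costalk of $\cS_V|_{S_\lambda}$ at $\lambda$ to $R\Gamma_c(S_\lambda,\cS_V)$ is an isomorphism. This map is $E$-equivariant. A cohomology class acts on a costalk through its restriction to the point. So $\xi_V$ acts on the weight space of $\lambda$ by $j_\lambda^*\xi=\sum_i\langle\chi_i,\lambda\rangle[\chi_i]$, and so does $\mathbf{h}$.
\end{proof}

\subsection{A Second System of Parameters}

By Definition \ref{large}(3), the map $\mathrm{in}:\gh\to\End(V)=V\otimes V^*$ is injective. Orthogonal projection for the trace form gives an ${}^LG$-equivariant left inverse $\mathrm{pr}$. Let $\mathrm{u}:k\to\End(V)$ be the unit. We use the same names for the corresponding morphisms of Satake sheaves, and define
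\[
\eta=\mathrm{pr}\circ(\xi_V\star\id)\circ\mathrm{u}:\ \delta\to\cS_{\gh}[2](1).
\]
All three factors are $W_F$-invariant, and hence so is $\eta$. Trivializing Tate twists over $C$, we define for $1\le j\le\dim V$
\begin{equation}\label{pj}
p_j=\mathrm{tr}\circ(\xi_V^{j-1}\star\id)\circ\mathrm{in}\circ\eta\ \in\ \Ext^{2j}(\delta,\delta)=H^{2j}(BL^+G,k).
\end{equation}
Completing the universal bundle along the distinguished divisor gives a map $\Bun_G\times\Spd C\to BL^+G$. We also write $p_j$ for the pullback of \eqref{pj} along this map.

\begin{proposition}\label{psop}
The classes $p_j$ form a system of parameters on $\Bun_G$.
\end{proposition}

\begin{proof}
By Lemmas \ref{fusion} and \ref{weights}, $\Psi(\xi_V\star\id)$ is left multiplication by $\mathbf{h}$ on $\End(V)$. Since $\mathbf{h}$ has coefficients in $\gh$, we get $\Psi(\eta)=\mathbf{h}$. It follows that
\[
p_j|_E=\mathrm{tr}(\mathbf{h}^j\mid V).
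\]
As an element of $\mathrm{Sym}(X^*(T)\otimes k)$, this is the function $x\mapsto\mathrm{tr}(\iota(x)^j\mid V)$ on $X_*(T)\otimes k$.

Suppose that all these functions vanish at $x$. Since $\dim V<\ell$, Newton's identities show that the semisimple operator $\iota(x)$ is zero on $V$. As $\gh\to\End(V)$ and $\iota\otimes k$ are injective, $x=0$. Thus $H^*(E,k)$ is finite over the algebra generated by the $p_j$. The same then holds for every subgroup of $E$.

Now let $E'\subset G_b(F)$ be an elementary abelian $\ell$-subgroup. The restriction of $p_j$ to $E'$ is its pullback along an embedding $E'\to L^+G(C)$. The kernel of the surjection $L^+G(C)\to G(C)$ is a limit of successive extensions of $C$-vector spaces, and $\ell$ is invertible in $C$. So $E'$ embeds in $G(C)$, and any two lifts of an embedding in $G(C)$ are conjugate. By Definition \ref{large}(1), $\ell$ is not a torsion prime for $G$. Every elementary abelian $\ell$-subgroup of $G(C)$ therefore lies in a maximal torus \cite{Ste}. Hence $E'$ is conjugate in $L^+G(C)$ to a subgroup of $E$, which finishes the proof.
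\end{proof}

\subsection{Proof of Theorem \ref{D}}

Hecke operators are the integral transforms whose kernels are the Satake sheaves. So $\eta$ induces, for every $A\in D(\Bun_G,k)$, a $W_F$-invariant element
\[
\eta_A\in\Hom(A,T_{\gh}A[2](1)).
\]
By \eqref{pj}, the action of each $p_j$ on $A$ factors through $\eta_A$.

The representation $\gh$ is self-dual and $\varphi$ is generic. Hence $(\mathrm{Ad}\circ\varphi)(1)$ has no trivial subquotient. Its annihilator in $k[W_F]$ is therefore not contained in the augmentation ideal. Choose $\alpha\in k[W_F]$ of augmentation $1$ in this annihilator.

Let $\mathcal{V}$ be the vector bundle on $\Par_{G,k}$ attached to $\gh$, with its tautological $W_F$-action twisted by the cyclotomic character. Put
\[
P(X)=\det(X-\alpha\mid\mathcal{V})\in\mathcal{O}(\Par_{G,k})[X],\qquad z=P(1).
\]
Then $z(\varphi)=1$, and $P(\alpha)=0$ on $\mathcal{V}$ by Cayley--Hamilton.

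Definition \ref{large}(1) implies that $\ell$ does not divide the order of $\pi_1(\widehat G)_{\mathrm{tors}}$. So the spectral action of \cite[Ch X]{FS} exists. Under it, $\mathcal{V}$ acts as $T_{\gh}(1)$ compatibly with $W_F$, and functions on $\Par_{G,k}$ act centrally. Thus $P(\alpha)=0$ on $T_{\gh}A(1)$. Since $\alpha\eta_A=\eta_A$, we get $z\eta_A=0$. Consequently, \emph{all the $p_j$ act by zero on any object on which $z$ is invertible}. Part (1) now follows from Proposition \ref{psop} and Theorem \ref{crit}.

For (2), let $N$ be a representation on which $z$ is invertible, and apply the above to $i_{1!}N$. Then $N$ is a direct summand of a shift of $N\otimes\cK(p_1,\dots,p_{\dim V})$. Let $K$ be compact open. By Lemma \ref{koszul}, the Koszul object restricts to a perfect complex on $K$. Tensoring a projective representation of $K$ with any representation gives a projective one. Therefore $N|_K$ has finite projective dimension.

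Choose a basis $U_1\supset U_2\supset\cdots$ of open normal pro-$p$ subgroups of $K$. Each $N^{U_i}$ has finite projective dimension over the self-injective algebra $k[K/U_i]$, so it is projective. The inclusions $N^{U_i}\subset N^{U_{i+1}}$ split, and so $N|_K$ is projective. It follows that $C_\bullet(\cB)\otimes N$, whose terms are sums of representations $\cInd_{G_\sigma}^{G(F)}(N|_{G_\sigma})$, is a projective resolution of $N$ of length $d$.

Finally, $z$ acts on an irreducible representation with parameter $\varphi$ by the scalar $z(\varphi)=1$. \qed

\appendix

\section{Examples}\label{examples}

We record three examples that show the role of the hypotheses.

First, suppose that $G(F)$ contains a subgroup $E$ of order $\ell$. The trivial representation over $k$ is finitely generated. It is not perfect, since its restriction to $E$ has infinite projective dimension. So $i_{1!}k$ is finitely generated but not compact, and Theorem \ref{B} is not covered by (B4).

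Second, let $G=\mathrm{GL}_2$ and let $\ell$ be an odd prime dividing $q+1$. Then $\ell$ is large for $G$, and $G(F)$ has an element of order $\ell$. The trivial representation fails the conclusion of Theorem \ref{D}, and its parameter $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ is not generic. So genericity cannot be dropped. It is not a necessary condition, however. If $\ell\nmid q^2-1$, then the same parameter is not generic, but every representation is projective over every compact open subgroup.

Third, Theorem \ref{A} needs some condition on $M$ when $\Lambda$ is not regular. Take $G$ trivial, $\Lambda=\Z/\ell^2$ and $M=N=\F_\ell$. The group has no cohomology in positive degree, while $\Ext^j_\Lambda(M,N)\ne0$ for all $j\ge 0$.

\end{document}
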